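\documentclass[11pt,oneside]{amsart}

\usepackage[hmargin=2.3cm,vmargin=2.2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cz}{\mathbb{C}}
\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Cl}{C^*_{\lambda}}
\newcommand{\tZ}{^{\otimes Z}}
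\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{K-theory for Lamplighter groups without the Baum-Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Li's K-theory formula for generalized Lamplighter groups holds over every countable group, for both reduced and full group C*-algebras. More generally, unitally $KK$-equivalent non-zero C*-algebras have equivariantly $KK$-equivalent Bernoulli shifts.
\end{abstract}

\maketitle

\section{Introduction}

The wreath product of two countable groups $\Sigma$ and $\Gamma$ is the group $\Sigma \wr \Gamma = (\bigoplus_{\Gamma} \Sigma) \rtimes \Gamma$, where $\Gamma$ permutes the summands by left translation. For finite $\Sigma$, one speaks of a generalized Lamplighter group. In that case the K-theory of the reduced C*-algebra $\Cl(\Sigma \wr \Gamma)$ was determined in \cite{FPV} for $\Gamma = \Zz$ and in \cite{Poo} for free groups. Building on \cite{CEL}, Li \cite{Li} found a formula for all $\Gamma$ which satisfy the Baum-Connes conjecture with coefficients. Chakraborty, Echterhoff, Kranz and Nishikawa \cite{CEKN} extended it to many infinite $\Sigma$ and to non-commutative Bernoulli shifts, under the same hypothesis on $\Gamma$ (see also \cite{Bun}). The hypothesis serves to reduce the problem to finite subgroups, by means of the Going-Down principle \cite{CEO}. It fails for some groups \cite{HLS}, and the recent preprints \cite{OAI1,OAI2} give counterexamples even with trivial coefficients.

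Our aim is to show that the formula needs no hypothesis on $\Gamma$ whatsoever.

To state the result, let $\Sigma$ be a finite group with $n$ non-trivial conjugacy classes. Write $C^*(\Sigma) = \Cz \oplus M_{k_1} \oplus \dotso \oplus M_{k_n}$, where $\Cz$ belongs to the trivial representation, and pick minimal projections $e_i \in M_{k_i}$. Let $\Phi$ be the $\Gamma$-set of finitely supported functions $\Gamma \to \{0, \dotsc, n\}$, and put $\Phi^{\times} = \Phi \setminus \{0\}$. Every $\varphi \in \Phi$ gives a projection $e_{\varphi} = \bigotimes_{\varphi(x) \neq 0} e_{\varphi(x)} \in C^*(\bigoplus_{\Gamma} \Sigma)$, which is $1$ for $\varphi = 0$. We denote the stabilizer of $\varphi$ by $\Gamma_{\varphi}$. It is finite unless $\varphi = 0$.

\begin{theorem}
\label{THM:main}
Let $\Sigma$ be a finite group and $\Gamma$ any countable group. The homomorphisms $\Cl(\Gamma_{\varphi}) \to \Cl(\Sigma \wr \Gamma)$, $\lambda_{\gamma} \mapsto e_{\varphi} \lambda_{\gamma}$, define a $KK$-equivalence from $\bigoplus_{[\varphi] \in \Gamma \backslash \Phi} \Cl(\Gamma_{\varphi})$ to $\Cl(\Sigma \wr \Gamma)$. In particular,
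$$
  K_*(\Cl(\Sigma \wr \Gamma)) \cong K_*(\Cl(\Gamma)) \oplus \bigoplus_{[\varphi] \in \Gamma \backslash \Phi^{\times}} K_*(\Cl(\Gamma_{\varphi})).
$$
The same statements hold for full group C*-algebras.
\end{theorem}

This is the formula of \cite[Theorem~1.1]{Li}, where the orbits in $\Phi^{\times}$ are listed according to the stabilizers of their supports. The $KK$-equivalence was obtained in \cite{Li} under the strong Baum-Connes conjecture. Since $K_1$ vanishes for finite groups, we get the following.

\begin{corollary}
\label{COR:K1}
For finite $\Sigma$ and countable $\Gamma$, the inclusion $\Gamma \subseteq \Sigma \wr \Gamma$ induces isomorphisms $K_1(\Cl(\Gamma)) \cong K_1(\Cl(\Sigma \wr \Gamma))$ and $K_1(C^*(\Gamma)) \cong K_1(C^*(\Sigma \wr \Gamma))$.
\end{corollary}

We can also allow infinite lamp groups. Let $\FIN^{\times}$ be the set of non-empty finite subsets of $\Gamma$, and let $\Gamma_F$ be the stabilizer of $F \in \FIN^{\times}$, a finite group. For a unital C*-algebra $A$, let $\tilde{A}$ be the suspension of the mapping cone of the unit map $\Cz \to A$. We call $A$ \emph{split} if there is an element of $KK(A,\Cz)$ which sends $[1_A]$ to $1$.

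\begin{theorem}
\label{THM:lamps}
Let $\Sigma$ and $\Gamma$ be countable groups.
\begin{enumerate}
\item[(i)] Let $I \subseteq C^*(\Sigma)$ be the kernel of the trivial representation. Then the inclusion of $C^*(\Gamma)$ extends to a $KK$-equivalence
$$
  C^*(\Gamma) \oplus \bigoplus_{[F] \in \Gamma \backslash \FIN^{\times}} I^{\otimes_{\max} F} \rtimes \Gamma_F \ \sim_{KK} \ C^*(\Sigma \wr \Gamma).
$$
\item[(ii)] Suppose that $A = \Cl(\Sigma)$ is split. This is the case if $\Sigma$ embeds coarsely into Hilbert space. Then the inclusion of $\Cl(\Gamma)$ extends to a $KK$-equivalence
$$
  \Cl(\Gamma) \oplus \bigoplus_{[F] \in \Gamma \backslash \FIN^{\times}} \tilde{A}^{\otimes F} \rtimes \Gamma_F \ \sim_{KK} \ \Cl(\Sigma \wr \Gamma).
$$
\item[(iii)] Conversely, if the conclusion of {\rm (ii)} holds for one amenable group $\Gamma$, then $\Cl(\Sigma)$ is split. For the group $\Sigma$ constructed in \cite{OAI1}, $\Cl(\Sigma)$ is not split.
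\end{enumerate}
\end{theorem}

Part (ii) removes the Baum-Connes hypothesis from \cite[Theorem~D]{CEKN}, and (iii) shows that the remaining condition on $\Sigma$ is the optimal one. For arbitrary $\Sigma$, the direct sum in (ii) is replaced by a filtration with the same pieces (Proposition~\ref{PROP:filtration}). The last sentence of (iii) is the only result here which depends on the preprint \cite{OAI1}.

These formulas come from a general property of Bernoulli shifts.

\begin{theorem}
\label{THM:Bernoulli}
Let $A$ and $B$ be non-zero separable unital C*-algebras, and suppose that some $KK$-equivalence between them sends $[1_A]$ to $[1_B]$. Then $A\tZ$ and $B\tZ$ are $KK^{\Gamma}$-equivalent for every countable group $\Gamma$ and every countable $\Gamma$-set $Z$.
\end{theorem}

For instance, the Bernoulli shifts on $\cO_{\infty}$ and on the Jiang-Su algebra are always $KK^{\Gamma}$-equivalent to $\Cz$. For finite $Z$, Theorem~\ref{THM:Bernoulli} goes back to Izumi \cite{Izu} (see \cite[Lemma~2.4]{CEKN}). For infinite $Z$, the arguments of \cite{Sza,CEKN} give isomorphisms on the K-theory of crossed products by finite subgroups, and the Baum-Connes conjecture is needed to go further.

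In the other direction, our results say something about that conjecture.

\begin{corollary}
\label{COR:BC}
Let $\Gamma$ be a countable group and $B$ a separable $\Gamma$-C*-algebra.
\begin{enumerate}
\item[(i)] Let $A$ be any non-zero separable unital C*-algebra. Then $\Gamma$ satisfies the Baum-Connes conjecture with coefficients in $A^{\otimes \Gamma} \otimes B$ if and only if it does so with coefficients in $B$.
\item[(ii)] $\Gamma$ satisfies the conjecture with coefficients in $B$ if and only if $K_*((\cO_2^{\otimes \Gamma} \otimes B) \rtimes_r \Gamma) = 0$.
\item[(iii)] Let $\Sigma$ be a countable group with the Haagerup property, for example a finite group. Then $\Sigma \wr \Gamma$ satisfies the conjecture with trivial coefficients if and only if $\Gamma$ does.
\end{enumerate}
\end{corollary}

Instead of restricting to finite subgroups, we construct inverses in $KK^{\Gamma}$ directly, as infinite tensor powers of Kasparov cycles. There are two steps. First, we modify cycles and homotopies so that they carry a distinguished vector, along which infinite tensor products can be formed. Secondly, we equip the infinite tensor product with a sum of anticommuting operators, one for each $z \in Z$, with weights which tend to infinity but change only boundedly under each group element. The operator is reminiscent of the infinite-dimensional Bott-Dirac operator of Higson and Kasparov \cite{HK}, and the estimate for the weights is of the kind used by Ozawa for wreath products in \cite{Oza}. The morphism which we invert in Theorem~\ref{THM:main} is the one from \cite{CEL,Li}.

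\section{Infinite tensor powers in $KK$-theory}
\label{SEC:powers}

Apart from multiplier algebras, all C*-algebras are separable. Hilbert modules are countably generated, $H_B$ is the standard Hilbert $B$-module, and representations may be degenerate. We write $x \cdot y$ for the Kasparov product of $x \in KK(A,B)$ and $y \in KK(B,C)$, and we refer to \cite{Bla} for the basic facts of $KK$-theory. We fix a countable group $\Gamma$ and a countable $\Gamma$-set $Z$, and we let $\FIN$ be the set of all finite subsets of $Z$. Tensor products are minimal. However, everything in this section remains true, with the same proofs, if all tensor powers are formed with the maximal tensor product.

It is important to allow non-unital algebras. A \emph{pointed C*-algebra} $(A,p)$ is a C*-algebra $A$ together with a non-zero projection $p \in A$. A homomorphism $f \colon (A,p) \to (B,q)$ is \emph{pointed} if $f(p) = q$. We set
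$$
  (A,p)\tZ = \varinjlim_{F \in \FIN} A^{\otimes F},
$$
where the connecting maps put $p$ into the new tensor factors. We write $A\tZ$ if $p$ is understood. Unital algebras are pointed by $1$ unless we say otherwise. $\Gamma$ acts on $A\tZ$ by permuting the factors, and $u_A \colon \Cz \to A\tZ$, $1 \mapsto p\tZ$, is equivariant. A pointed homomorphism $f$ induces an equivariant homomorphism $f\tZ$ with $f\tZ \circ u_A = u_B$. A homotopy $(f_t)$ of pointed homomorphisms induces a homotopy $(f_t\tZ)$.

The following contains Theorem~\ref{THM:Bernoulli}. Its proof takes up this section.

\begin{theorem}
\label{THM:pointed}
Let $(A,p)$ and $(B,q)$ be pointed C*-algebras.
\begin{enumerate}
\item[(i)] If a pointed homomorphism $f \colon A \to B$ is a $KK$-equivalence, then $f\tZ$ is a $KK^{\Gamma}$-equivalence.
\item[(ii)] If there is a $KK$-equivalence $x \in KK(A,B)$ with $[p] \cdot x = [q]$, then there is a $KK^{\Gamma}$-equivalence from $A\tZ$ to $B\tZ$ which carries $[u_A]$ to $[u_B]$.
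\end{enumerate}
\end{theorem}

We work with a variant of the Cuntz picture of $KK$-theory.

\begin{definition}
A \emph{cycle} from $(A,p)$ to $(B,q)$ is a triple $c = (E,\pi^+,\pi^-)$, consisting of a Hilbert $B$-module $E$ and homomorphisms $\pi^+ \colon A \to \cL(qB \oplus E)$ and $\pi^- \colon A \to \cL(E)$, such that $\pi^+(a) - (0 \oplus \pi^-(a))$ is compact for all $a \in A$. Its \emph{defect} is the operator $\pi^+(p) - (1 \oplus \pi^-(p))$. We call $c$ \emph{pointed} if its defect is zero.
\end{definition}

The projection $P$ onto the summand $qB$ is compact, so the defect is always compact. The Cuntz pair $(\pi^+, 0 \oplus \pi^-)$ defines a class $[c] \in KK(A,B)$. We identify cycles which differ by a unitary isomorphism of the modules $E$. The \emph{identity cycle} $\mathbf{1}_A$ has $E = (1-p)A$ and $\pi^- = 0$, while $\pi^+$ is left multiplication on $pA \oplus E = A$. It is pointed, and $[\mathbf{1}_A] = 1$.

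Cycles can be pulled back and pushed forward along pointed homomorphisms, the latter using $qB \otimes_g B' = g(q)B'$. We write $f^*c$ and $g_*c$. Both operations preserve pointed cycles. A \emph{homotopy} is a cycle $h$ from $(A,p)$ to $(C([0,1],B),q)$, and we put $h_t = (\ev_t)_* h$. Given $\rho \colon A \to \cL(E')$, we set $c \oplus \rho = (E \oplus E', \pi^+ \oplus \rho, \pi^- \oplus \rho)$. The module $C([0,1],E) \oplus C_0((0,1],E')$ gives a homotopy from $c$ to $c \oplus \rho$, which is pointed if $c$ is.

We also need to glue cycles. For a pointed homomorphism $g \colon (B,q) \to (B',q')$, let
$$
  \Cyl(g) = \{ (b,b') \in B \oplus C([0,1],B') : b'(0) = g(b) \},
$$
pointed by $(q,q')$. Let $\pr(b,b') = b$ and $\epsilon(b,b') = b'(1)$. Suppose that $c$ is a cycle from $A$ to $B$ and $h$ is a homotopy with $h_0 = g_*c$. The fibre product of their modules over the module of $h_0$ is a Hilbert $\Cyl(g)$-module. A compatible pair of compact operators acts on it as a compact operator. Indeed, after subtracting a compact lift of the first operator, we are left with a compact operator over the ideal $C_0((0,1],B')$. So we obtain a cycle $c \cup h$ from $A$ to $\Cyl(g)$ with
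\begin{equation}
\label{EQ:glue}
  \pr_*(c \cup h) = c \quad \text{and} \quad \epsilon_*(c \cup h) = h_1.
\end{equation}
The case $g = \ev_1$ shows that homotopies can be concatenated.

\begin{lemma}
\label{LEM:Cuntz}
Every element of $KK(A,B)$ is the class of a cycle. Any two cycles with the same class are the ends of a homotopy.
\end{lemma}

\begin{proof}
$KK(A,B)$ is the set of homotopy classes of Cuntz pairs, that is, of pairs of homomorphisms $\rho^{\pm} \colon A \to \cL(H_B)$ with compact difference \cite[\S~4.1]{JT}. A Cuntz pair on a module $M$ gives the cycle $(M, 0 \oplus \rho^+, \rho^-)$, which has the same class, and homotopies of Cuntz pairs give homotopies of cycles. This proves the first claim.

For the second, let $c = (E,\pi^+,\pi^-)$ be a cycle. After adding the zero representation on $H_B$, we have $qB \oplus E \cong H_B$ by the stabilization theorem. It remains to connect $c$ to the cycle $(qB \oplus E, 0 \oplus \pi^+, 0 \oplus \pi^-)$ given by its Cuntz pair. Here $0 \oplus \pi^+$ acts on $qB \oplus qB \oplus E$. Conjugate this representation by the rotations in the two copies of $qB$, which are compact perturbations of $1$. This is a homotopy of cycles, and it ends at the sum of $c$ and the zero representation on $qB$.
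\end{proof}

Next we remove the defect, by the usual argument for projections of essential codimension zero (compare \cite{BDF}). As $p \neq 0$, there is a representation $\rho$ of $A$ on a separable Hilbert space $H$ such that both $\rho(p)$ and $1 - \rho(p)$ have infinite rank. We call such a representation \emph{large}, and we also write $\rho$ for $\rho \otimes 1$ on $H \otimes H_B$. Recall that for an ideal $I \subseteq B$ and a Hilbert $B$-module $M$, the kernel of $\cK(M) \to \cK(M \otimes_B B/I)$ is $\cK(MI)$.

\begin{lemma}
\label{LEM:defect}
Let $c = (E,\pi^+,\pi^-)$ be a cycle from $(A,p)$ to $(B,q)$, let $\rho$ be a large representation of $A$, and let $I \subseteq B$ be an ideal. Assume one of the following:
\begin{enumerate}
\item[(a)] $K_0(I) = 0$, and the defect of $c$ becomes zero over $B/I$;
\item[(b)] $I = B$ and $[p] \cdot [c] = [q]$.
\end{enumerate}
Put $M = qB \oplus E \oplus (H \otimes H_B)$. Then there is a unitary $U \in 1 + \cK(MI)$ such that the cycle
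$$
  c^U = \big( E \oplus (H \otimes H_B), \ \Ad U \circ (\pi^+ \oplus \rho), \ \pi^- \oplus \rho \big)
$$
is pointed. Moreover, $[c^U] = [c]$.
\end{lemma}

\begin{proof}
Let $J = \cK(MI)$. As $M \cong H_B$, we have $K_0(J) \cong K_0(I)$. The projections
$$
  r^+ = \pi^+(p) \oplus \rho(p) \quad \text{and} \quad r^- = 1 \oplus \pi^-(p) \oplus \rho(p)
$$
agree modulo $J$. So both lie in $Y = J + \Cz r^- + \Cz(1 - r^-)$, which is a split extension of $\Cz^2$ by $J$, and $[r^+] - [r^-]$ lies in $K_0(J) \subseteq K_0(Y)$. This class is zero. In case (a) this is clear. In case (b), we have $[r^+] - [r^- - P] = [p] \cdot [c]$ and $[P] = [q]$ in $K_0(J) \cong K_0(B)$.

Hence there are $m$ and a unitary $W \in M_{2m+1}(Y)$ with $W(r^+ \oplus 1_m \oplus 0_m)W^* = r^- \oplus 1_m \oplus 0_m$. Let $W_0$ be the unitary matrix over $\Cz r^- + \Cz(1 - r^-)$ which agrees with $W$ modulo $J$. It commutes with $r^- \oplus 1_m \oplus 0_m$. Replacing $W$ by $W_0^* W$, we may thus assume $W \in 1 + M_{2m+1}(J)$.

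Now absorb the first copy of $M^m$ into $\rho(p)H \otimes H_B$ and the second into $(1 - \rho(p))H \otimes H_B$. This gives a unitary $M \oplus M^m \oplus M^m \to M$ which carries $r^{\pm} \oplus 1_m \oplus 0_m$ to $r^{\pm}$, for both signs. It carries $W$ to a unitary $U \in 1 + J$ with $U r^+ U^* = r^-$, as required. Since $U - 1$ is compact, $c^U$ is a cycle and $[c^U] = [c \oplus \rho] = [c]$.
\end{proof}

We come to the main construction.

\begin{proposition}
\label{PROP:power}
To every pointed cycle $c$ from $(A,p)$ to $(B,q)$ one can attach an element $c\tZ \in KK^{\Gamma}(A\tZ,B\tZ)$ in such a way that
\begin{enumerate}
\item[(i)] $(f^*c)\tZ = [f\tZ] \cdot c\tZ$ and $(g_*c)\tZ = c\tZ \cdot [g\tZ]$ for pointed homomorphisms $f$ and $g$;
\item[(ii)] $h_0\tZ = h_1\tZ$ for every pointed homotopy $h$, and in particular $(c \oplus \rho)\tZ = c\tZ$;
\item[(iii)] $\mathbf{1}_A\tZ = 1$.
\end{enumerate}
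\end{proposition}

\begin{proof}
\emph{The weight.} Fix a proper function $w \colon Z \to [1,\infty)$ such that
$$
  C_{\gamma} := \sup_{z \in Z} |w(\gamma^{-1}z) - w(z)| < \infty \quad \text{for all } \gamma \in \Gamma.
$$
For example, choose a proper length function $|\cdot|$ on $\Gamma$ and representatives $z_1, z_2, \dotsc$ of the orbits, and set $w(z) = j + \min \{ |\gamma| : \gamma z_j = z \}$ for $z \in \Gamma z_j$. We claim that for every $r > 0$,
\begin{equation}
\label{EQ:weight}
  \text{only finitely many } F \in \FIN \text{ satisfy } \sum_{z \in F} w(z)^2 \leq r |F|.
\end{equation}
Indeed, at least half of the points of such a set $F$ lie in the finite set $\{ w^2 \leq 2r \}$. This bounds $|F|$. Hence it bounds $w$ on $F$, and so confines $F$ to a fixed finite set.

\medskip
\emph{The module.} Let $c = (E,\pi^+,\pi^-)$. Grade $\hat{E} = qB \oplus E \oplus E$ so that the first two summands are even and the third is odd. Put $\pi = \pi^+ \oplus \pi^-$ and $\xi = (q,0,0)$. Let $S$ be the odd self-adjoint operator which vanishes on $qB$ and exchanges the two copies of $E$. As $c$ is a pointed cycle, $[S,\pi(a)]$ is compact for all $a \in A$, and
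\begin{equation}
\label{EQ:pi(p)}
  \pi(p) = 1 \oplus \pi^-(p) \oplus \pi^-(p).
\end{equation}

Let $\cE$ be the inductive limit of the graded exterior tensor powers $\hat{E}^{\otimes F}$, $F \in \FIN$, where the connecting maps put $\xi$ into the new factors. As $\langle \xi,\xi \rangle = q$, this is a graded Hilbert $B\tZ$-module. $\Gamma$ acts on $\cE$ by permuting the factors, with the Koszul signs. This makes sense because $\xi$ is even. For a homogeneous operator $X \in \cL(\hat{E})$, let $X_z \in \cL(\cE)$ be $X$ acting in the factor $z$, again with the Koszul signs. Then $\gamma X_z \gamma^{-1} = X_{\gamma z}$, and operators in different factors commute in the graded sense.

Since $\pi(p)\xi = \xi$, there is an equivariant representation $\Pi$ of $A\tZ$ on $\cE$ with $\Pi(\bigotimes a_z)(\bigotimes \eta_z) = \bigotimes \pi(a_z)\eta_z$. If $a_z = p$ outside the finite set $K$, then
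\begin{equation}
\label{EQ:Pi}
  \Pi \Big( \bigotimes_{z} a_z \Big) = p_K \prod_{z \in K} \pi(a_z)_z,
\end{equation}
where $p_K$ is the projection which acts by $\pi(p)$ in all factors outside $K$.

The decomposition $\hat{E} = qB \oplus (E \oplus E)$ gives an orthogonal decomposition
$$
  \cE = \bigoplus_{F \in \FIN} \cE_F, \qquad \cE_F = (E \oplus E)^{\otimes F} \otimes q^{\otimes Z \setminus F} B^{\otimes Z \setminus F},
$$
with $\gamma \cE_F = \cE_{\gamma F}$. Note that the identity of the last tensor factor is compact. On $\cE_F$, the operators $S_z$ with $z \in F$ are anticommuting self-adjoint unitaries, and the other $S_z$ vanish.

\medskip
\emph{Scales.} Let $\cF_n$ be the convex set of functions in $C_c((0,1])$ which take values in $[0,1]$ and are equal to $1$ on $[1/n,1]$. By a \emph{scale} for $c$ we mean a strictly positive contraction $k \in \cK(E)$ commuting with $\pi^-(p)$, together with functions $f_n \in \cF_n$, such that the operators $v_n = 1 \oplus f_n(k) \oplus f_n(k)$ satisfy
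\begin{equation}
\label{EQ:scale}
  \sum_{n=1}^{\infty} \big\| [S(1 - v_n),\pi(a)] \big\| < \infty
\end{equation}
for all $a$ in a dense subset of $A$.

A suitable $k$ is obtained by averaging a strictly positive contraction with its conjugate under $2\pi^-(p) - 1$. Given any such $k$ and any sequence $(a_j)$ in $A$, we can choose the $f_n$ so that \eqref{EQ:scale} holds for all $a_j$. Indeed, it suffices to arrange that
$$
  \| [S,\pi(a_j)](1 - v_n) \| \leq 2^{-n} \quad \text{and} \quad \| [v_n,\pi(a_j)] \| \leq 2^{-n} \quad \text{for } j \leq n.
$$
As $[S,\pi(a_j)]$ is compact, the first inequality holds for every $f_n \in \cF_m$ once $m \geq n$ is large. The operators $1 \oplus f(k) \oplus f(k)$, $f \in \cF_m$, form a convex set which contains an approximate unit of $\cK(\hat{E})$, and therefore a quasicentral one \cite[3.12.14]{Ped}. This gives the second inequality.

\medskip
\emph{The operator.} Fix a scale and put $\ell = \sum_n (1 - f_n)$. The sum is locally finite on $(0,1]$, so $\ell$ is continuous, and $\ell(t) \to \infty$ as $t \to 0$. The operators $(0 \oplus k \oplus k)_z$, $z \in F$, commute with each other and with all $S_y$. Their joint functional calculus is a non-degenerate homomorphism $C_0((0,1]^F) \to \cK(\cE_F)$. We extend it to bounded continuous functions and suppress it in the notation. For a bounded continuous function $m = (m_z) \colon (0,1]^F \to \Rz^F$, put $\cl(m) = \sum_{z \in F} S_z m_z \in \cL(\cE_F)$. In terms of the Euclidean structure of $\Rz^F$, we have
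\begin{equation}
\label{EQ:Clifford}
  \cl(m)\cl(m') + \cl(m')\cl(m) = 2 \langle m,m' \rangle, \quad \text{and hence} \quad \| \cl(m) \| \leq \sup |m|.
\end{equation}
If $m$ vanishes at infinity, then $\cl(m)$ is compact. Now define
$$
  d_F(t) = \big( w(z) + \ell(t_z) \big)_{z \in F} \in \Rz^F, \qquad R = \bigoplus_{F \in \FIN} \cl \Big( \frac{d_F}{(1 + |d_F|^2)^{1/2}} \Big).
$$
$R$ is an odd self-adjoint contraction. We show in three steps that $(\cE,\Pi,R)$ is a $\Gamma$-equivariant Kasparov module.

First, $1 - R^2$ acts on $\cE_F$ by the function $(1 + |d_F|^2)^{-1}$. This function vanishes at infinity and is bounded by $(1 + \sum_{z \in F} w(z)^2)^{-1}$. So the blocks of $1 - R^2$ are compact and their norms tend to zero. Hence $1 - R^2$ is compact.

Secondly, $\gamma R \gamma^{-1}$ is given by the same formula as $R$, with $d'_F(t) = (w(\gamma^{-1}z) + \ell(t_z))_{z \in F}$ in place of $d_F$. We have $|d_F - d'_F| \leq C_{\gamma} |F|^{1/2}$. The inequality $\big| x/|x| - y/|y| \big| \leq 2|x - y|/|x|$, applied to $x = (1,d_F)$ and $y = (1,d'_F)$, yields
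$$
  \Big| \frac{d_F}{(1 + |d_F|^2)^{1/2}} - \frac{d'_F}{(1 + |d'_F|^2)^{1/2}} \Big| \leq \frac{2 C_{\gamma} |F|^{1/2}}{(1 + |d_F|^2)^{1/2}} \leq 2 C_{\gamma} \Big( \frac{|F|}{1 + \sum_{z \in F} w(z)^2} \Big)^{1/2}.
$$
By the first bound, every block of $\gamma R \gamma^{-1} - R$ is compact. By the second bound, \eqref{EQ:Clifford} and \eqref{EQ:weight}, the norms of the blocks tend to zero. Hence $\gamma R \gamma^{-1} - R$ is compact.

Thirdly, we consider commutators. Let $D$ act by $\cl(d_F)$ on $C_c((0,1]^F)\cE_F$. On the algebraic direct sum of these spaces, $D$ is symmetric and $1 + D^2$ is bijective. So $D \pm i$ have dense range, and the closure, again denoted by $D$, is self-adjoint and regular \cite[Chapter~9]{Lan}. We have $R = D(1 + D^2)^{-1/2}$, and $D$ has compact resolvent by the first step. Consider the elementary tensors with entries in $qB \oplus E_0 \oplus E_0$, almost all equal to $\xi$, where $E_0 = \bigcup_n f_n(k)E$. Their span is a core for $D$, because the functions $f_n^{\otimes F}$ are eventually $1$ on any compact subset of $(0,1]^F$, and $d_F f_n^{\otimes F}$ is bounded. On this core,
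$$
  D = \sum_{y \in Z} \Big( w(y) S_y + \sum_{n} (S(1 - v_n))_y \Big),
$$
and each vector is annihilated by all but finitely many terms. Let $a$ satisfy \eqref{EQ:scale} and let $z \in Z$. The even operator $\pi(a)_z$ commutes with the terms with $y \neq z$. So for $\eta$ and $\zeta$ in the core,
$$
  \langle D\eta, \pi(a)_z \zeta \rangle - \langle \eta, \pi(a)_z D\zeta \rangle = \langle \eta, X_z \zeta \rangle, \qquad X = w(z)[S,\pi(a)] + \sum_n [S(1 - v_n),\pi(a)] \in \cL(\hat{E}).
$$
As $D$ is self-adjoint, it follows that $\pi(a)_z$ preserves its domain and that $[D,\pi(a)_z] = X_z$ is bounded. Since $D$ has compact resolvent, $[R,\pi(a)_z]$ is compact by the theorem of Baaj and Julg \cite{BJ} (see \cite[\S~17.11]{Bla}). By continuity, this holds for all $a \in A$. By \eqref{EQ:pi(p)}, $\pi(p)$ commutes with $P$, $S$ and $0 \oplus k \oplus k$, so the projections $p_K$ commute with $R$. In view of \eqref{EQ:Pi}, $R$ commutes with $\Pi(A\tZ)$ modulo compact operators.

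We let $c\tZ$ be the class of $(\cE,\Pi,R)$. For the moment, it may depend on the scale.

\medskip
\emph{Independence of the scale, and properties {\rm (i)--(iii)}.} Suppose that two scales have the same $k$, and let $R$, $R'$ be the resulting operators. All coordinates of the functions $d_F$ are positive. So by \eqref{EQ:Clifford}, $Q = RR' + R'R$ acts on each $\cE_F$ by a non-negative function. In particular, $Q$ commutes with $R$ and $R'$. Then
$$
  (1 + \sin\theta \cos\theta \, Q)^{-1/2} (\cos\theta \, R + \sin\theta \, R'), \qquad 0 \leq \theta \leq \tfrac{\pi}{2},
$$
is an operator homotopy of equivariant Kasparov modules. Thus the class does not depend on the $f_n$.

Let $g \colon B \to B'$ be pointed. A scale $(k,(f_n))$ for $c$ gives the scale $(k \otimes 1,(f_n))$ for $g_*c$. The map $(\bigotimes \eta_z) \otimes (\bigotimes b_z) \mapsto \bigotimes (\eta_z \otimes b_z)$ identifies the push-forward of $(\cE,\Pi,R)$ along $g\tZ$ with the Kasparov module of $g_*c$. So $(g_*c)\tZ = c\tZ \cdot [g\tZ]$ for these scales. If $h$ is a pointed homotopy with a scale, and $h_t$ carries the induced scale, it follows that $h_t\tZ = h\tZ \cdot [\ev_t\tZ]$. This class does not depend on $t$.

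Given two choices $k$ and $k'$ for $c$, apply this to the constant homotopy, with the strictly positive element $t \mapsto (1-t)k + tk'$ of $C([0,1],\cK(E))$ and suitable $f_n$. We conclude that $c\tZ$ does not depend on $k$ either. Now (ii) and the second formula in (i) are proved. For the first formula, choose a scale for $c$ such that \eqref{EQ:scale} also holds on the image under $f$ of a dense sequence. This is a scale for $f^*c$ as well, and it produces $(\cE, \Pi \circ f\tZ, R)$.

Finally, for $c = \mathbf{1}_A$, the even part of $\hat{E}$ is $A$, and $\pi$ vanishes on the odd part. So $\cE$ is the direct sum of $A\tZ$, on which $\Pi$ is left multiplication, and an invariant submodule on which $\Pi$ vanishes. As $\Pi$ takes values in $\cK(\cE)$, we may replace $R$ by $0$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:pointed}]
(i) By Lemma~\ref{LEM:Cuntz}, there is a cycle $c$ from $(B,q)$ to $(A,p)$ with $[c] = [f]^{-1}$. Let $\rho$ be a large representation of $B$. Then $\rho \circ f$ is a large representation of $A$.

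By Lemma~\ref{LEM:Cuntz} again, there is a homotopy $h$ with $h_0 = f^*c$ and $h_1 = \mathbf{1}_A$. Its defect vanishes at $t = 1$. Apply Lemma~\ref{LEM:defect}~(a) to $h$, $\rho \circ f$ and the contractible ideal $C_0([0,1),A)$. We get a pointed homotopy $h^U$ with $U_1 = 1$. Its ends are $f^*(c^{U_0})$ and $\mathbf{1}_A \oplus (\rho \circ f)$, where $c^{U_0}$ is formed with $\rho$. As $f(p) = q$, the cycles $c^{U_0}$ and $f^*(c^{U_0})$ have the same defect, so $c^{U_0}$ is pointed. Proposition~\ref{PROP:power} yields
$$
  [f\tZ] \cdot (c^{U_0})\tZ = 1.
$$

Next, choose a homotopy $h'$ from $f_*c$ to $\mathbf{1}_B$, and form the cycle $c \cup h'$ from $B$ to $\Cyl(f)$. The map $\epsilon \colon \Cyl(f) \to B$ is surjective. Its kernel $I$ is the mapping cone of $f$, so $K_0(I) = 0$. By \eqref{EQ:glue}, the defect of $c \cup h'$ becomes zero over $\Cyl(f)/I$. So Lemma~\ref{LEM:defect}~(a) gives a pointed cycle $c'$ from $B$ to $\Cyl(f)$ with $\epsilon_* c' = \mathbf{1}_B \oplus \rho$. Since $\epsilon$ is homotopic to $f \circ \pr$ through pointed homomorphisms, we obtain
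$$
  (\pr_* c')\tZ \cdot [f\tZ] = (c')\tZ \cdot [\epsilon\tZ] = 1.
$$
Thus $[f\tZ]$ has an inverse on each side and is invertible.

\medskip
(ii) By (i), it is enough to join $(A,p)$ to $(B,q)$ by a zigzag of pointed homomorphisms which are $KK$-equivalences. By Lemma~\ref{LEM:Cuntz} and Lemma~\ref{LEM:defect}~(b), $x$ is the class of a pointed cycle $(E,\pi^+,\pi^-)$. Adding the zero representation on $(1-q)B$, we may assume that $M = qB \oplus E$ contains $B = qB \oplus (1-q)B$ as a direct summand. Let $J = \cK(M)$. The embedding $j \colon (B,q) \to (J,P)$ as a full corner is pointed and is a $KK$-equivalence.

The algebra $Y = \{ (a,T) \in A \oplus \cL(M) : T - \pi^+(a) \in J \}$ is an extension of $A$ by $J$. It has the two splittings $s^+(a) = (a,\pi^+(a))$ and $s^-(a) = (a, 0 \oplus \pi^-(a))$, and $[s^+] - [s^-]$ is the image of $x \cdot [j]$ in $KK(A,Y)$. As the cycle is pointed, $s^+(p)$ is the orthogonal sum of $s^-(p)$ and $P$. Define $s \colon A \to M_2(Y)$ and $\mu \colon A \oplus J \to M_2(Y)$ by
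$$
  s(a) = \diag(s^+(a),0), \qquad \mu(a,T) = V \diag(s^-(a),T) V^*, \qquad V = \begin{pmatrix} 1-P & P \\ P & 1-P \end{pmatrix}.
$$
Then $\mu(p,P) = s(p)$. By split exactness, $\mu$ is a $KK$-equivalence, and $[s] = (1, x \cdot [j]) \cdot [\mu]$. Consider
$$
  X = \{ (a,g,b) \in A \oplus C([0,1],M_2(Y)) \oplus (A \oplus J) : g(0) = s(a), \ g(1) = \mu(b) \},
$$
pointed by $(p,s(p),(p,P))$. Let $\alpha \colon X \to A$ and $\alpha' \colon X \to A \oplus J$ be the projections onto the first and last entries, and let $\beta \colon X \to J$ be the second component of $\alpha'$. The map $\alpha$ has the completely positive contractive section $a \mapsto (a,(1-t)s(a),0)$, and its kernel is the mapping cone of $\mu$. So $\alpha$ is a $KK$-equivalence. Since $\mu \circ \alpha'$ is homotopic to $s \circ \alpha$, we have $[\alpha'] = [\alpha] \cdot (1, x \cdot [j])$. Hence $[\beta] = [\alpha] \cdot x \cdot [j]$ is invertible too. The desired zigzag is
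$$
  A \xleftarrow{\ \alpha\ } X \xrightarrow{\ \beta\ } J \xleftarrow{\ j\ } B. \qedhere
$$
\end{proof}

\section{K-theory for Bernoulli crossed products and wreath products}

We begin with a general pointed C*-algebra $(A,p)$. The suspended mapping cone of $\Cz \to A$, $1 \mapsto p$, is
$$
  \tilde{A} = \{ g \in C([0,1], C_0(\Rz) \otimes A) : g(0) \in C_0(\Rz) \otimes p, \ g(1) = 0 \}.
$$
We use the triangulated structure of $KK^{\Gamma}$ from \cite{MN}, and we omit the connecting morphism when writing exact triangles. By Bott periodicity, there is an exact triangle $\Cz \to A \to \tilde{A}$ in $KK$. If some element of $KK(A,\Cz)$ sends $[p]$ to $1$, then this triangle splits, and the next result applies with $B = \tilde{A}$. It should be compared with \cite[Theorem~B]{CEKN}.

\begin{proposition}
\label{PROP:split}
Suppose that there is a $KK$-equivalence from $\Cz \oplus B$ to $A$ which sends $[(1,0)]$ to $[p]$. Then there is a $KK^{\Gamma}$-equivalence from $\bigoplus_{F \in \FIN} B^{\otimes F}$ to $(A,p)\tZ$ which is $[u_A]$ on the summand $F = \emptyset$. Consequently,
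$$
  (A,p)\tZ \rtimes_r \Gamma \ \sim_{KK} \ \bigoplus_{[F] \in \Gamma \backslash \FIN} B^{\otimes F} \rtimes_r \Gamma_F,
$$
where $\Gamma_F$ is the stabilizer of $F$. The same holds with full crossed products, and with maximal tensor powers.
\end{proposition}

\begin{proof}
For finite $K \subseteq Z$, we have $(\Cz \oplus B)^{\otimes K} = \bigoplus_{F \subseteq K} B^{\otimes F}$. If $\Cz \oplus B$ is pointed by $(1,0)$, the connecting maps are the inclusions of summands. Hence $(\Cz \oplus B,(1,0))\tZ = \bigoplus_{F \in \FIN} B^{\otimes F}$, and Theorem~\ref{THM:pointed}~(ii) gives the first claim. The rest follows from Kasparov's descent and Green's imprimitivity theorem.
\end{proof}

Without any assumption on $(A,p)$, the same pieces appear in a filtration.

\begin{proposition}
\label{PROP:filtration}
Let $(A,p)$ be any pointed C*-algebra. There are a $\Gamma$-C*-algebra $A_{\infty}$ and invariant subalgebras $\Cz = A_0 \subseteq A_1 \subseteq \dotso$ with dense union such that
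\begin{enumerate}
\item[(i)] there is a $KK^{\Gamma}$-equivalence from $A_{\infty}$ to $(A,p)\tZ$ which carries the inclusion of $A_0$ to $[u_A]$;
\item[(ii)] $A_{\infty}$ is the homotopy direct limit of the $A_n$ in $KK^{\Gamma}$;
\item[(iii)] for every $n \geq 1$, there is an exact triangle $A_{n-1} \to A_n \to \bigoplus_{|F| = n} \tilde{A}^{\otimes F}$ in $KK^{\Gamma}$ whose first map is the inclusion.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0 \to \cK \to \cT_0 \to C_0(\Rz) \to 0$ be the reduced Toeplitz extension. It is semisplit, and $\cT_0$ is $KK$-contractible. Let $e \in \cK$ be a projection of rank one, and put
$$
  T' = \{ g \in C([0,1], \cT_0 \otimes A) : g(0) \in \cT_0 \otimes p, \ g(1) \in \cK \otimes A \}, \qquad T = T' / C_0((0,1], \cK \otimes A).
$$
The map $\ev_1 \colon T' \to \cK \otimes A$ is a semisplit surjection. Its kernel is the mapping cone of $\cT_0 \to \cT_0 \otimes A$, which is $KK$-contractible. So $\ev_1$ is a $KK$-equivalence. Applying the symbol map pointwise gives a semisplit surjection $T' \to \tilde{A}$. Its kernel is $\{ g \in C([0,1], \cK \otimes A) : g(0) \in \cK \otimes p \}$, which is homotopy equivalent to $\cK$ via $\ev_0$. Hence we have a semisplit extension
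$$
  0 \to \cK \to T \xrightarrow{\ \sigma\ } \tilde{A} \to 0,
$$
and $T' \to T$ is a $KK$-equivalence by the five lemma. We have found pointed $KK$-equivalences
$$
  (A,p) \to (\cK \otimes A, e \otimes p) \leftarrow (T', e \otimes p) \to (T,e).
$$
Put $A_{\infty} = (T,e)\tZ$.

The multiplier projections $r_F = (1-e)^{\otimes F} \otimes e^{\otimes Z \setminus F}$, $F \in \FIN$, of $A_{\infty}$ are mutually orthogonal, and their sum converges strictly to $1$. Let $Q_n = \sum_{|F| \leq n} r_F$ and $A_n = Q_n A_{\infty} Q_n$. As $eTe = \Cz e$, we have $A_0 = \Cz e\tZ$. So (i) follows from Theorem~\ref{THM:pointed}~(i). The compressions $A_{\infty} \to A_n$ are equivariant completely positive contractions which converge pointwise to the identity. By \cite[\S~2.4]{MN}, this implies (ii).

For (iii), let $|F| = n$. The homomorphism $\sigma^{\otimes F} \otimes \id \colon A_{\infty} \to \tilde{A}^{\otimes F} \otimes (T,e)^{\otimes Z \setminus F}$ annihilates $r_G$ unless $G \supseteq F$. So it sends $Q_n$ to $1 \otimes e^{\otimes Z \setminus F}$ and restricts to a homomorphism $A_n \to \tilde{A}^{\otimes F}$. It vanishes on $T^{\otimes K}$ unless $F \subseteq K$. Hence these maps combine to an equivariant homomorphism
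$$
  \sigma_n \colon A_n \to \bigoplus_{|F| = n} \tilde{A}^{\otimes F}.
$$
Let $T_1 = (1-e)T(1-e)$ and $\cK_1 = (1-e)\cK(1-e)$. Compressing by $1-e$, we find a completely positive contractive section $\tau \colon \tilde{A} \to T_1$ of $\sigma$. The maps $\tau^{\otimes F} \colon \tilde{A}^{\otimes F} \to T_1^{\otimes F} = r_F A_{\infty} r_F$ have orthogonal ranges. So their sum is an equivariant completely positive contractive section of $\sigma_n$. With $J_n = \ker \sigma_n$, we get an exact triangle $J_n \to A_n \to \bigoplus_{|F| = n} \tilde{A}^{\otimes F}$.

It remains to show that the invariant corner $A_{n-1} = Q_{n-1} J_n Q_{n-1}$ is full in $J_n$, for then its inclusion is a $KK^{\Gamma}$-equivalence. Let $J' \subseteq J_n$ be the ideal generated by $A_{n-1}$. It suffices to check that $r_F J_n r_F \subseteq J'$ for $|F| \leq n$. This is clear if $|F| < n$. If $|F| = n$, then $r_F J_n r_F$ is the kernel of $\sigma^{\otimes F}$ on $T_1^{\otimes F}$. Semisplit extensions stay exact under tensor products, so this kernel is the sum over $z \in F$ of the ideals $\cK_1 \otimes T_1^{\otimes F \setminus \{z\}}$. As $e$ is full in $\cK$, the ideal belonging to $z$ lies in the closed span of $r_F A_n r_{F \setminus \{z\}} A_n r_F$, and hence in $J'$.
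\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:BC}]
We recall the following from \cite[\S\S~4--5]{MN}. A $\Gamma$-C*-algebra is weakly contractible if it is $KK^H$-contractible for all finite subgroups $H \subseteq \Gamma$. Let $\langle \mathcal{CI} \rangle \subseteq KK^{\Gamma}$ be the localizing subcategory generated by the algebras induced from finite subgroups. The tensor product of a weakly contractible algebra with an object of $\langle \mathcal{CI} \rangle$ is zero in $KK^{\Gamma}$. There is an exact triangle $\sP \to \Cz \to \sN$ with $\sP \in \langle \mathcal{CI} \rangle$ and $\sN$ weakly contractible. Finally, $\Gamma$ satisfies the Baum-Connes conjecture with coefficients in $B$ if and only if $K_*((\sN \otimes B) \rtimes_r \Gamma) = 0$.

Take $Z = \Gamma$ in Proposition~\ref{PROP:filtration}. Non-empty finite subsets of $\Gamma$ have finite stabilizers, so $\bigoplus_{|F| = n} \tilde{A}^{\otimes F}$ lies in $\langle \mathcal{CI} \rangle$ for $n \geq 1$. Thus all the maps $\sN \otimes A_{n-1} \to \sN \otimes A_n$ are $KK^{\Gamma}$-equivalences. Passing to the homotopy direct limit, we see that
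\begin{equation}
\label{EQ:N}
  \id \otimes u_A \colon \sN \to \sN \otimes A^{\otimes \Gamma} \quad \text{is a } KK^{\Gamma}\text{-equivalence}.
\end{equation}
Tensoring with $B$ gives (i).

Let $H \subseteq \Gamma$ be a finite subgroup. The inclusion $(\Cz,1) \to (\Cz \oplus \cO_2,(1,0))$ is a $KK$-equivalence. So by Theorem~\ref{THM:pointed}~(i), the inclusion of the summand $\Cz$ into $\bigoplus_{F \subseteq H} \cO_2^{\otimes F}$ is a $KK^H$-equivalence. Therefore $\cO_2^{\otimes H}$ is $KK^H$-contractible, and so is $\cO_2^{\otimes \Gamma} = \cO_2^{\otimes H} \otimes \cO_2^{\otimes \Gamma \setminus H}$. It follows that $\sP \otimes \cO_2^{\otimes \Gamma}$ is zero in $KK^{\Gamma}$. Together with \eqref{EQ:N}, this gives
\begin{equation}
\label{EQ:O2}
  \cO_2^{\otimes \Gamma} \ \sim_{KK^{\Gamma}} \ \sN \otimes \cO_2^{\otimes \Gamma} \ \sim_{KK^{\Gamma}} \ \sN,
\end{equation}
which proves (ii).

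For (iii), we use the following case of \cite[Theorem~2.1]{CEO}. Let $\Lambda \rtimes \Gamma$ be a semidirect product of countable groups, and suppose that $\Lambda \rtimes H$ satisfies the Baum-Connes conjecture for all finite $H \subseteq \Gamma$. Then $\Lambda \rtimes \Gamma$ satisfies the conjecture with trivial coefficients if and only if $\Gamma$ satisfies it with coefficients in $\Cl(\Lambda)$. For $\Lambda = \bigoplus_{\Gamma} \Sigma$, the groups $\Lambda \rtimes H$ have the Haagerup property, so they satisfy the conjecture with arbitrary coefficients \cite{HK}. As $\Cl(\Lambda) = \Cl(\Sigma)^{\otimes \Gamma}$, (iii) follows from (i).
\end{proof}

We turn to the formulas for wreath products, keeping $Z = \Gamma$. We have
$$
  \Cl(\Sigma \wr \Gamma) = \Cl(\Sigma)^{\otimes \Gamma} \rtimes_r \Gamma \quad \text{and} \quad C^*(\Sigma \wr \Gamma) = C^*(\Sigma)^{\otimes_{\max} \Gamma} \rtimes \Gamma.
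$$

\begin{proof}[Proof of Theorem~\ref{THM:main} and Corollary~\ref{COR:K1}]
Let $A = C^*(\Sigma)$. Let $\delta_0, \dotsc, \delta_n$ be the minimal projections of $\Cz^{n+1}$, and let $\varepsilon_{ij}$, $0 \leq i,j \leq n$, be the matrix units of $M_{n+1}$. Define a pointed homomorphism
$$
  f \colon (\Cz^{n+1},\delta_0) \to (M_{n+1} \otimes A, \varepsilon_{00} \otimes 1), \qquad f(\delta_0) = \varepsilon_{00} \otimes 1, \quad f(\delta_i) = \varepsilon_{ii} \otimes e_i \ \ (i \geq 1).
$$
As observed in \cite{Li}, the classes $[1], [e_1], \dotsc, [e_n]$ form a basis of $K_0(A)$, because the remaining summand of $A$ is one-dimensional. So $f$ is an isomorphism on K-theory. Both algebras are finite dimensional, and thus $f$ is a $KK$-equivalence. By Theorem~\ref{THM:pointed}~(i),
$$
  f^{\otimes \Gamma} \colon c_0(\Phi) \to \cK(\ell^2 \Phi) \otimes A^{\otimes \Gamma}, \qquad \delta_{\varphi} \mapsto \varepsilon_{\varphi\varphi} \otimes e_{\varphi},
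$$
is a $KK^{\Gamma}$-equivalence. Hence the composition
$$
  \bigoplus_{[\varphi] \in \Gamma \backslash \Phi} \Cl(\Gamma_{\varphi}) \to c_0(\Phi) \rtimes_r \Gamma \to (\cK(\ell^2 \Phi) \otimes A^{\otimes \Gamma}) \rtimes_r \Gamma \cong \cK(\ell^2 \Phi) \otimes \Cl(\Sigma \wr \Gamma)
$$
is a $KK$-equivalence. Here the first map, $\lambda_{\gamma} \mapsto \delta_{\varphi} \lambda_{\gamma}$, is the inclusion of a full corner. The last map comes from the permutation representation on $\ell^2 \Phi$, which implements the action on $\cK(\ell^2 \Phi)$. The composition sends $\lambda_{\gamma} \in \Cl(\Gamma_{\varphi})$ to $\varepsilon_{\varphi\varphi} \otimes e_{\varphi} \lambda_{\gamma}$, as claimed. The same argument applies to full crossed products. For $\varphi = 0$ we get the canonical inclusion, and all other summands are finite dimensional. This gives Corollary~\ref{COR:K1}.
\end{proof}

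\begin{proof}[Proof of Theorem~\ref{THM:lamps}]
(i) The extension $0 \to I \to C^*(\Sigma) \to \Cz \to 0$ is split by the unit map. So Proposition~\ref{PROP:split} applies with $B = I$, maximal tensor powers and full crossed products.

(ii) The formula is Proposition~\ref{PROP:split} with $B = \tilde{A}$. Suppose that $\Sigma$ embeds coarsely into Hilbert space. By \cite{Tu}, there are a proper $\Sigma$-C*-algebra $Y$ and elements $\eta \in KK^{\Sigma}(\Cz,Y)$ and $d \in KK^{\Sigma}(Y,\Cz)$ such that $\eta \cdot d$ restricts to $1$ on every finite subgroup. Let $j$ and $j_r$ denote full and reduced descent, and let $\chi \colon C^*(\Sigma) \to \Cz$ be the trivial representation. Since $Y \rtimes_r \Sigma = Y \rtimes \Sigma$, we can form $j_r(\eta) \cdot j(d) \cdot [\chi] \in KK(\Cl(\Sigma),\Cz)$. Its pull-back to $C^*(\Sigma)$ is $j(\eta \cdot d) \cdot [\chi]$. So it sends $[1]$ to the image of $\eta \cdot d$ in $KK(\Cz,\Cz)$, which is $1$. Thus $\Cl(\Sigma)$ is split.

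(iii) If $\Gamma$ is amenable, then $\Cl(\Gamma)$ has a character. If the conclusion of (ii) holds, then the class of this character extends to an element of $KK(\Cl(\Sigma \wr \Gamma),\Cz)$, which sends $[1]$ to $1$. Restricting it to $\Cl(\Sigma)$ shows that $\Cl(\Sigma)$ is split.

Let $\beta \in K_0(C^*(\Zz^2))$ be the Bott class of rank zero. By \cite[Theorem~1.1]{OAI1}, there are a finitely generated torsion-free group $\Sigma$ and an embedding $i \colon \Zz^2 \to \Sigma$ with two properties. The image $\beta_r$ of $\beta$ in $K_0(\Cl(\Sigma))$ is zero, and some class in $H^2(B\Sigma;\Zz)$ restricts to a generator of $H^2(B\Zz^2;\Zz)$. By \cite[Theorem~1.2]{HS}, the maximal assembly map does not annihilate any K-homology class which is detected by cohomology of degree two. Applied to the Dirac class of the torus, this shows that the image $\beta_{\max}$ of $\beta$ in $K_0(C^*(\Sigma))$ is not zero, as noted in \cite[\S~1.2]{OAI1}.

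Suppose that $x \in KK(\Cl(\Sigma),\Cz)$ satisfies $[1] \cdot x = 1$. By Fell's absorption principle, there is a homomorphism $\Delta \colon \Cl(\Sigma) \to C^*(\Sigma) \otimes \Cl(\Sigma)$ with $\Delta(\lambda_g) = g \otimes \lambda_g$. On $C^*(\Zz^2) = C(\mathbb{T}^2)$, it is induced by the multiplication of $\mathbb{T}^2$. Now $K^*(\mathbb{T}^2)$ is an exterior algebra on two primitive odd generators, whose product is $\pm \beta$. Therefore
$$
  0 = \Delta_*(\beta_r) = \beta_{\max} \otimes [1] + [1] \otimes \beta_r + \omega,
$$
where $\omega$ is a sum of exterior products of two $K_1$-classes. Apply $\id \otimes x$. It annihilates $\omega$, because $K_1(\Cz) = 0$. As $\beta_r = 0$, we are left with $\beta_{\max} = 0$, a contradiction.
\end{proof}

All the results stated in the introduction are now proved.

\begin{remark}
The equivalences behind Theorem~\ref{THM:main} and Theorem~\ref{THM:lamps} live in $KK^{\Gamma}$, so they can be tensored with any $\Gamma$-C*-algebra before taking crossed products. The proofs also apply to permutational wreath products $(\bigoplus_Z \Sigma) \rtimes \Gamma$, where the stabilizers $\Gamma_{\varphi}$ and $\Gamma_F$ may be infinite.
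\end{remark}

\begin{remark}
Theorem~\ref{THM:Bernoulli} would be false if we allowed the zero algebra. Indeed, $\cO_2$ is $KK$-equivalent to $0$, but by \eqref{EQ:O2}, $\cO_2^{\otimes \Gamma}$ is non-zero in $KK^{\Gamma}$ whenever $\Gamma$ violates the Baum-Connes conjecture with some coefficients. In the proof, the condition $p \neq 0$ enters through the existence of large representations. So the Baum-Connes hypothesis cannot be removed from every K-theory computation for Bernoulli shifts: by Corollary~\ref{COR:BC}, the statement $K_*(\cO_2^{\otimes \Gamma} \rtimes_r \Gamma) = 0$ is equivalent to the conjecture for $\Gamma$ with trivial coefficients.
\end{remark}

\end{document}
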